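\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{sublem}[thm]{Sublemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}

\newcommand{\head}[1]{\medskip\noindent{\bf #1 }}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cH}{\mathcal H}
\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bP}{\mathbb P}
\newcommand{\bfC}{\mathbf C}
\newcommand{\GL}{\mathrm{GL}^+(2,\bR)}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\rel}{rel}

\title{Higher rank orbit closures in genus zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every $\GL$-orbit closure of rank at least two in a genus zero stratum of quadratic differentials is a full locus of covers of a genus zero stratum. Thus Mirzakhani's conjecture holds in every hyperelliptic locus. This was previously known for strata with at most two zeros. In the hardest case the covering map is reconstructed from two degenerations, following the diamonds of Apisa and Wright.
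\end{abstract}

\tableofcontents

\section{Introduction}

The closure of a $\GL$-orbit of translation surfaces is an algebraic variety, cut out in period coordinates by real linear equations \cite{EM,EMM,FiB}. Such varieties are called invariant subvarieties. Mirzakhani conjectured that those of rank at least two all arise from strata by covering constructions; see \cite{Wfield} and \cite[Remark 1.3]{AWd}. A few counterexamples have since been found \cite{MMW,EMMW}, and it is not known how much of the conjecture survives.

We show that it holds without exception for quadratic differentials on the sphere.

\subsection{Genus zero strata}

Following \cite{AWd}, an invariant subvariety $\cM$ is a \emph{full locus of covers} of a stratum $\cQ$ if its surfaces cover surfaces in $\cQ$, and every deformation of the covered surface lifts to $\cM$. Strata may have marked points, so the branch points are allowed to move.

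\begin{thm}\label{T:main}
Every invariant subvariety of rank at least two in a genus zero stratum of quadratic differentials is a full locus of covers of a genus zero stratum.
\end{thm}

There is no restriction on the number or the orders of the zeros. The statement fails in genus one, where $\cQ(1^3,-1^3)$ contains the gothic locus \cite{MMW}.

\subsection{Hyperelliptic loci}

Holonomy double covers identify genus zero strata with the components of the hyperelliptic loci in strata of Abelian differentials. Call a translation surface \emph{primitive} if it admits no translation cover of degree greater than one onto another surface. We will derive Theorem \ref{T:main} from the following.

\begin{thm}\label{T:prim}
If the orbit closure of a primitive hyperelliptic translation surface has rank at least two, then it is a component of a hyperelliptic locus.
\end{thm}

Full loci of covers of strata are cut out by rational equations, and surfaces in rank one subvarieties are completely periodic \cite[Theorem 1.5]{Wcyl}. So we obtain:

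\begin{cor}\label{C:intro}
Every invariant subvariety of hyperelliptic surfaces of rank at least two has field of definition $\mathbb Q$. Every primitive hyperelliptic translation surface is either completely periodic or has dense orbit in a component of a hyperelliptic locus.
\end{cor}

These results apply, for example, to the double of every simply connected polygon whose angles are multiples of $\pi/2$. Almost every such polygon was treated in \cite{AEZ}. We do not classify rank one subvarieties.

\subsection{Additional remarks}

\head{Context.} Apisa classified the higher rank subvarieties of hyperelliptic components of Abelian strata, which correspond to genus zero strata with one zero, and posed the problem for the other hyperelliptic loci \cite[Remark 2]{Ap18}. He later proved Theorem \ref{T:main} for strata with at most two zeros, and suggested that it may hold in general \cite[Theorem 1.5]{Ap21}. That is the closest earlier result. We do not use it.

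For any number of zeros, the theorem was known when the double cover has genus two or three \cite{Mc,NW,AN}, and when the rank is at least $g/2+1$, where $g$ is the genus of the double cover \cite{MW18,AWh}. Finiteness results appear in \cite{EFW}, and recent work on other parts of the classification problem includes \cite{SY,Ya}.

\head{Techniques.} The hardest case is rank two and rel zero. There we use the central idea of \cite{AWd}: a covering map can be recovered from covering maps on two degenerations which agree on a common further degeneration. Collapsing cylinders would lead to rank one subvarieties, which we cannot classify. So we stretch the cylinders to infinite height instead, and obtain surfaces made of infinite strips. The heights of the strips range over a three-dimensional cone. We show that this cone has only three facets, using the ``overcollapse'' deformation of \cite{AWd} and the fact that disjoint curves on a sphere are dual to a tree. (Such trees were exploited in \cite{Li,Ap18}.) Crossing the facets then determines the surface.

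Strips and their flips are standard in the theory of stability conditions \cite{HKK,BMQS}, and the resulting operation on ribbon graphs is a generalized Kauer move \cite{Ka,So}.

In all other cases we use Filip's Hodge-theoretic description of invariant subvarieties \cite{FiA,FiB}. Naranjo and Pirola showed that a family of $r$-dimensional Abelian varieties dominated by hyperelliptic Jacobians has at most $2r-1$ moduli \cite{NP}. We observe that a subvariety of rank $r$ attains the analogous bound, and we determine when equality holds. Lemmas \ref{L:D}--\ref{L:rnc} adapt arguments from \cite{NP,Pi}. We prove them in full, since our Hodge structures need not be defined over $\mathbb Q$.

\head{Organization.} Section \ref{S:diamond} contains the gluing lemma. Section \ref{S:prelim} recalls background and reduces Theorem \ref{T:main} to Theorem \ref{T:prim}. Section \ref{S:strips} introduces strip diagrams, which Section \ref{S:rank2} uses to treat rank two and rel zero. Section \ref{S:hodge} treats the remaining cases, and depends only on Section \ref{S:prelim}.

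\head{Conventions.} Translation surfaces have no marked points unless we say so. The set of zeros is $\Sigma$, and the hyperelliptic involution is $J$. We regard invariant subvarieties as properly immersed orbifolds, so each point has a single tangent space.

\section{A diamond lemma for stretched cylinders}\label{S:diamond}

Let $\bfC$ be a collection of parallel cylinders on $(X,\omega)$. Cut along their core curves and prolong each half-cylinder to infinite height. We call the result $\Str_\bfC(X,\omega)$. It is a possibly disconnected surface with a differential having simple poles.

Say that a half-translation cover is \emph{tidy} if it sends every zero to a zero or a simple pole. The following is our substitute for the Diamond Lemma \cite[Lemma 2.3]{AWd}. Here the two covers agree at the base of the diamond automatically.

\begin{lem}\label{L:diamond}
Let $(X,\omega)$ be horizontally periodic, with its horizontal cylinders partitioned into nonempty sets $\bfC_1$ and $\bfC_2$. Suppose that for $a=1,2$ there is a surface $Y_a\in\cQ(1,-1^3,-2)$ such that each component of $\Str_{\bfC_a}(X,\omega)$ containing a cylinder of $\bfC_{3-a}$ is a tidy cover of a positive rescaling of $Y_a$.

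Then $(X,\omega)$ is a translation cover of a surface in $\cH(2)$.
\end{lem}

\begin{proof}
Write $f_a$ for the given covers. By tidiness, the preimage of the infinite cylinder of $Y_a$ consists of infinite cylinders. So $Y_a$ is horizontally periodic and also has a finite horizontal cylinder. The three horizontal rays from its zero therefore cannot all end at simple poles. Hence they form a \emph{lollipop}: a loop, together with a stick ending at a pole. One side of the lollipop is the infinite cylinder. The other is a finite cylinder ending in a segment between the two remaining simple poles.

A \emph{level} of $X$ is a component of the union of its horizontal saddle connections. Call it \emph{mixed} if it borders both $\bfC_1$ and $\bfC_2$. By tidiness, the mixed levels are exactly the components of the preimage of the lollipop, under either $f_1$ or $f_2$.

We claim that $f_1$ and $f_2$ agree near each mixed level. Under either map, the lifts of the loop are the saddle connections with $\bfC_1$ on one side and $\bfC_2$ on the other. The rest of the level covers the stick and has the same collection on both sides. Along the boundary of that collection, consecutive lifts of the loop are separated by twice the length of the stick. So the level determines the lengths of the loop and the stick, and the side on which the stick lies. The two lollipops thus have isometric neighborhoods, with matching sides. Under this identification $f_1=f_2$ near any one lift of the loop, and hence near the whole level by analytic continuation.

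Each region of $X$ complementary to the mixed levels contains cylinders from only one collection, say $\bfC_{3-a}$. The mixed levels bordering it lie in a single component of $\Str_{\bfC_a}(X,\omega)$, so their loops have equal length. Since $X$ is connected, all the loops have equal length. We may therefore rescale $Y_1$ and $Y_2$ so that no further rescaling is needed.

Remove the infinite cylinders from $Y_1$ and $Y_2$ and glue what remains along the lollipop. This gives a surface $Y\in\cQ(1,-1^5)$. Use $f_1$ on the regions made of $\bfC_2$, and $f_2$ on the regions made of $\bfC_1$. By the claim these define a cover $X\to Y$, which lifts to the holonomy double cover of $Y$.
\end{proof}

\section{Preliminaries on orbit closures}\label{S:prelim}

Let $\cM$ be an invariant subvariety. Its tangent space at $(X,\omega)$ is the complexification $T_\bC$ of a subspace $T\subset H^1(X,\Sigma;\bR)$. Relative cycles define linear functionals on $T$. We write $p$ for the projection to absolute cohomology and $\langle\cdot,\cdot\rangle$ for the intersection form.

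\subsection{Rank, rel and Hodge theory}

The space $p(T)$ is symplectic \cite{AEM}. Its dimension is twice the \emph{rank} of $\cM$, and $\rel(\cM)=\dim(T\cap\ker p)$.

\begin{thm}[Filip \cite{FiA}, {\cite[Theorem 1.3 and Section 4]{FiB}}]\label{T:filip}
Let $V=p(T_\bC)\cap H^{1,0}(X)$. Then $p(T_\bC)=V\oplus\overline V$, and the relative cohomology class of every holomorphic form in $V$ lies in $T_\bC$.
\end{thm}

\subsection{Cylinders}

Parallel cylinders are \emph{$\cM$-parallel} if their core curves define proportional functionals on $T$. The \emph{standard shear} of an equivalence class $\bfC$ of $\cM$-parallel cylinders is $\sum_{C\in\bfC}h_C\gamma_C^*$. Here $h_C$ is the height of $C$, and $\gamma_C^*$ is intersection with its core curve.

\begin{thm}[Wright \cite{Wcyl}, Mirzakhani--Wright {\cite[Theorem 1.5]{MW17}}]\label{T:cyl}
The standard shear of an equivalence class $\bfC$ lies in $T$. If $\rel(\cM)=0$, its multiples are the only linear combinations of the $\gamma_C^*$, $C\in\bfC$, that lie in $T$.
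\end{thm}

Suppose that $\rel(\cM)=0$. Then along any path in $\cM$ on which the cylinders of $\bfC$ persist, they remain an equivalence class and the ratios of their heights are constant.

The standard shears of distinct horizontal classes are independent and pairwise orthogonal, so the number of horizontal classes is at most the rank. Some horizontally periodic surface attains this bound \cite[Theorem 1.10]{Wcyl}. After a generic change in the real parts of its periods, it also has dense orbit.

We will also use that every horocycle orbit closure contains a horizontally periodic surface \cite{SW}.

\subsection{The boundary}

Suppose that a path in $\cM$ converges, in the partial compactification of \cite{MW17}, to a possibly disconnected surface $X'$. Then $X'$ lies in an invariant subvariety whose real tangent space $T'$ is the subspace of $T$ annihilating the vanishing cycles \cite{MW17,CW}. The image of $T'$ in $H^1(X')$ is symplectic, and the intersection forms of $X$ and $X'$ agree on $T'$ \cite[Section 3]{AWh}.

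Say that $\rho\in T$ is \emph{dual} to a cycle $w$ if $\langle\rho,b\rangle=b(w)$ for all $b\in H^1(X)$.

\begin{lem}\label{L:local}
Let $\rel(\cM)=0$. Let $\Gamma_0$ be an embedded graph of saddle connections whose functionals are multiples of a nonzero $u\in T^*$. Suppose that some path in $\cM$ converges by contracting exactly $\Gamma_0$. Then the vector $\rho\in T$ with $\langle\rho,\cdot\rangle=u$ is dual to a cycle supported on $\Gamma_0$.
\end{lem}

\begin{proof}
The edges of $\Gamma_0$ span the vanishing cycles, so $T'=\ker u$. The vector $\rho$ lies in $T'$ and is orthogonal to $T'$, so its image in $H^1(X')$ is zero. Thus $\rho$ vanishes on every closed curve in $X\setminus\Gamma_0$. The claim follows by Poincar\'e duality.
\end{proof}

\subsection{Covers and marked points}

A translation surface that is not a torus cover covers a primitive surface, and this cover is unique up to isomorphism; see \cite[Theorem 2.6]{Mo} and \cite{AWm}.

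\begin{thm}[Mirzakhani--Wright, Apisa, Apisa--Wright]\label{T:full}
An invariant subvariety of hyperelliptic surfaces whose rank equals the genus $g\geq2$ is a component of a hyperelliptic locus. In any invariant subvariety of marked surfaces lying over such a component, the marked points consist of free points, fixed points of $J$, and pairs exchanged by $J$, with no further constraints.
\end{thm}

These statements are \cite[Theorems 1.1 and 2.4]{MW18}. The second is proved in \cite{Ap20,AWm}.

\begin{proof}[Proof of Theorem \ref{T:main} given Theorem \ref{T:prim}]
Let $(X,\omega)$ be the holonomy double cover of a surface with dense orbit in the given subvariety. Let $\pi:(X,\omega)\to(X_0,\omega_0)$ be its cover of a primitive surface. The orbit closure of $(X_0,\omega_0)$ has the same rank, since $\pi^*$ identifies the two spaces $p(T)$.

By uniqueness, $J$ descends to an involution $J_0$ negating $\omega_0$. The sphere $X/J$ covers $X_0/J_0$, so $X_0$ is hyperelliptic. By Theorem \ref{T:prim}, the orbit of $(X_0,\omega_0)$ is dense in a component of a hyperelliptic locus.

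Now mark the branch points of $\pi$ and the images of any marked points. By Theorem \ref{T:full}, their images on $X_0/J_0$ are singularities or free marked points. So $X_0/J_0$ has dense orbit in a genus zero stratum with marked points, and the orbit closure of $X/J$ is a full locus of covers of that stratum.
\end{proof}

\section{Preliminaries on strips}\label{S:strips}

In this section and the next, $\cM$ is an invariant subvariety of hyperelliptic surfaces of rank two and rel zero. So $T$ is symplectic of dimension four, and $J$ acts on it by $-1$.

Fix an equivalence class $\bfC$ on a surface $(X,\omega)\in\cM$, with standard shear $\sigma$. It is preserved by $J$. Set
$$Z=\Str_\bfC(X,\omega)\qquad\text{and}\qquad L=T/\bR\sigma.$$
By Theorem \ref{T:cyl}, the three-dimensional space $L$ is the image of $T$ in $H^1(Z,\Sigma;\bR)$.

Each cylinder of $\bfC$ gives two poles $v,v'$ of $Z$. Let $\gamma_v$ be the loop around $v$, oriented like the core curves. Its functional is $c_vc$, where $c\in L^*$ is fixed and $c_v=c_{v'}>0$.

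Any compact path of deformations of $Z$ within its stratum, with periods in $L_\bC$, comes from a path in $\cM$. Indeed, lift the periods to $T_\bC$, and use $\sigma$ to make the cylinders of $\bfC$ so tall that they persist along the whole path.

\subsection{Strip diagrams}

Rotate $X$ so that it has no horizontal saddle connections and $\operatorname{Im}c(\omega)>0$. The horizontal flow is minimal, so every infinite horizontal ray meets $\bfC$. Hence $Z$ is a finite union of bi-infinite horizontal strips, with exactly one zero on each boundary line. We call any decomposition of this kind a \emph{strip diagram}.

The two zeros of a strip are joined by a saddle connection, which we orient upward and call an \emph{edge}. We use the same letter for an edge and its functional on $L$. The edges form a graph $\Gamma$, onto which $Z$ deformation retracts.

The dual ribbon graph $G$ has a vertex for each pole and an edge for each strip. Its \emph{half-edges} are the left and right ends of the strips, and $\iota$ denotes the involution exchanging them. Half-edges are cyclically ordered upward at right poles and downward at left poles. The involution $J$ preserves these cyclic orders and the functionals of the edges. As a cycle on $\Gamma$, the loop $\gamma_v$ is the sum of the edges at $v$.

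Define the cone
$$K=\{y\in L: e(y)\geq0\text{ for every edge }e\}.$$
Every point of $L_\bC$ with imaginary part in the interior of $K$ is realized by a surface with the same diagram. The cone is three-dimensional, and $c$ is positive on $K\setminus\{0\}$. In particular, $c$ does not define a facet.

\subsection{Flips}

Let $u\geq0$ define a facet of $K$, and let $U$ be the set of edges that are multiples of $u$. Since $c$ is not a multiple of $u$, every pole has a half-edge outside $U$. For such a half-edge $x$, let $R(x)$ be the maximal, possibly empty, sequence of half-edges of $U$ immediately after $x$.

\begin{lem}\label{L:flip}
Some deformation of $Z$ with periods in $L_\bC$ has the following strip diagram.
\begin{enumerate}
\item Each $R(x)$ is moved, with its order preserved, to the position immediately before $\iota x$.
\item Each functional in $U$ is negated.
\item Each other edge $e=\{x,\iota x\}$ has functional $e+\sum_{f\in R(x)}f+\sum_{f\in R(\iota x)}f$.
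\end{enumerate}
The same holds with ``before'' and ``after'' exchanged throughout.
\end{lem}

We call the first operation \emph{flipping} $U$.

\begin{proof}
Deform until $u(\omega)$ is real and positive, keeping the periods of the other edges in the upper half plane. The strips of $U$ now have height zero, and no zeros have collided.

Let $e\notin U$ have right half-edge $x$. The top line of its strip contains the top endpoint of $e$, followed to the right by the edges of $R(x)$ in order. Symmetrically, the bottom line contains the bottom endpoint of $e$, followed to the left by the edges of $R(\iota x)$.

Now move $u(\omega)$ slightly into the lower half plane. The zeros on the top line descend from left to right, and the last one bounds the new strip of $e$. The bottom line is symmetric, which gives (3). Each edge of $R(x)$ now points downward, which gives (2). The horizontal leaves crossing it continue to the left, under the preceding edges of $R(x)$, to the left pole of $e$. This and its symmetric counterpart give (1).

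Making $u(\omega)$ real and negative instead gives the mirror image statement.
\end{proof}

\section{Rank two and rel zero}\label{S:rank2}

The goal of this section is the following.

\begin{thm}\label{T:stretch}
There is a surface $Y\in\cQ(1,-1^3,-2)$ with the following property. On each component of $Z$, either every cycle has functional a multiple of $c$, or there is a tidy cover to a positive rescaling of $Y$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{T:prim} in rank two and rel zero, given Theorem \ref{T:stretch}]
Choose a horizontally periodic $(X,\omega)\in\cM$ with dense orbit and exactly two horizontal classes $\bfC_1,\bfC_2$. It is primitive, because loci of covers are closed and invariant, and $\cM$ contains a primitive surface.

The two classes are not $\cM$-parallel, so Theorem \ref{T:stretch} verifies the hypothesis of Lemma \ref{L:diamond}. Hence $(X,\omega)\in\cH(2)$, and $\cM=\cH(2)$ by dimension.
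\end{proof}

\subsection{Balanced cycles}

Let $Z_j$ be the components of $Z$. For a cycle $w$ on $Z$, let $w_j$ be its part in $Z_j$. Put $T_0=\ker c\subset T$.

A class in $T_0$ vanishes on every $\gamma_v$, so it induces a class on the compactification $\overline Z_j$. The intersection form of $\overline Z_j$ thus gives an alternating form on the plane $T_0/\bR\sigma$. This form equals $\Theta_j\langle\cdot,\cdot\rangle$ for a constant $\Theta_j$. If an element of $T$ is dual to a cycle $w$ on $Z$, then that element lies in $T_0$, and so
\begin{equation}\label{E:share}
b(w_j)=\Theta_j\,b(w)\qquad\text{for all }b\in T_0\text{ and all }j.
\end{equation}

\begin{defn}
A real cycle $w$ on $\Gamma$ is \emph{balanced} if $Jw=-w$, some element of $T$ is dual to $w$, and \eqref{E:share} holds for all $b\in T$.
\end{defn}

The next lemma is the main use of genus zero.

\begin{lem}\label{L:tree}
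The space of balanced cycles has dimension at most three.
\end{lem}

\begin{proof}
It suffices to show that a balanced cycle $w$ whose functional on $L$ vanishes is zero. Since $T$ is symplectic, $w$ is null-homologous in $X$. So $w=\sum b_v\gamma_v$ with $b_v+b_{v'}=0$. We have $J\gamma_v=-\gamma_{Jv}$, so by averaging we may assume $b_{Jv}=b_v$. The balancing condition says that
$$\sum_{v\in Z_j}b_vc_v=0\qquad\text{for every }j.$$

If $J$ preserves a cylinder of $\bfC$, it exchanges its two poles, so $b$ vanishes at both. The core curves of the other cylinders project to disjoint simple closed curves on the sphere $X/J$. Their dual graph is a tree, whose vertices are the $J$-orbits of components of $Z$. The numbers $b_vc_v$ define a flow on this tree that is conserved at every vertex. Such a flow is zero.
\end{proof}

\begin{lem}\label{L:facet}
Let $u$ define a facet of $K$, and let $U$ be the set of edges that are multiples of $u$. There is a balanced cycle $w_U$ supported on $U$ whose functional is $u$.
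\end{lem}

\begin{proof}
Let the periods of $U$ tend to zero while the other edges converge in the upper half plane and $\bfC$ stays tall. This contracts exactly the edges of $U$. Lemma \ref{L:local} gives a cycle $w$ on $U$ with functional $u$, to which an element of $T$ is dual. Since $J$ acts by $-1$ on $H_1(X)$, we may replace $w$ by $(w-Jw)/2$.

The functional of each $w_j$ is a multiple of $u$. Since $u$ is nonzero on $T_0$, equation \eqref{E:share} shows that the multiple is $\Theta_j$.
\end{proof}

\subsection{Overcollapsing}

We now construct one more balanced cycle.

\begin{lem}\label{L:area}
Suppose that $\bfC$ is horizontal. Let $A_j$ be the area of $Z_j$ outside its infinite cylinders. Then $A_j=\Theta_j\sum_kA_k$.
\end{lem}

\begin{proof}
Horocycle flow preserves the $A_j$ and the heights and circumferences of $\bfC$. The $\Theta_j$ are locally constant. By passing to a limit along the horocycle orbit, we may thus assume that the surface is horizontally periodic.

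If $\bfC$ covers the surface there is nothing to prove. Otherwise the remaining horizontal cylinders $D$ form a single equivalence class. Their core curves have functionals $\ell_Dd$, where $\ell_D$ is the circumference and $d$ is not a multiple of $c$. Up to sign, their standard shear is dual to $w=\sum h_D\gamma_D$, and $w_j$ has functional $A_jd$. Now apply \eqref{E:share}.
\end{proof}

\begin{lem}\label{L:theta}
There are numbers $\theta_v\geq0$ such that $\sum\theta_v\gamma_v$ is balanced, and $\theta_v=0$ if and only if every edge at $v$ is a multiple of $c$.
\end{lem}

\begin{proof}
Fix $x$ in the interior of $K$ with $c(x)=1$. Fix $y\in L$ with $c(y)=0$, such that only the edges that are multiples of $c$ vanish on $y$. For $s\in[-1,1]$ consider the surface with periods $x+isy$. It has our diagram, rotated so that the strips are vertical. Lift this path to surfaces $X_s\in\cM$ whose periods are affine functions of $s$.

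The class $\bfC$ is horizontal on each $X_s$. Its complement collapses at $s=0$ and reopens on the other side. We measure how much height $\bfC$ loses in the process.

The edges at $v$ form a closed polygon around $v$, and the infinite cylinder at $v$ begins at the outermost vertex of this polygon. Choose one vertex of the polygon, and let $\phi_v(s)\geq0$ be the vertical distance from it to the outermost one. Set
$$\theta_v=\phi_v(1)+\phi_v(-1).$$
This is the difference between the largest and smallest partial sums of the numbers $e(y)$ around $v$. So it vanishes exactly when claimed, and $\theta_{Jv}=\theta_v$. Note also that $\phi_v(0)=0$.

The height of the cylinder with poles $v,v'$ is an affine function of $s$, minus $\phi_v(s)+\phi_{v'}(s)$. For every $s$ these heights are proportional to the coefficients of $\sigma$. Taking the second difference at $s=-1,0,1$ shows that the same is true of the numbers $\theta_v+\theta_{v'}$. Thus a multiple of $\sigma$ is dual to $\sum\theta_v\gamma_v$.

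Similarly, truncate $Z_j$ at a fixed large distance beyond the chosen vertices. The resulting area is affine in $s$. So $A_j$ is an affine function of $s$, plus $\sum_{v\in Z_j}c_v\phi_v(s)$. Second differences in Lemma \ref{L:area} give
$$\sum_{v\in Z_j}\theta_vc_v=\Theta_j\sum_v\theta_vc_v,$$
which is the balancing condition.
\end{proof}

\begin{prop}\label{P:three}
In every strip diagram, $K$ has exactly three facets, defined by independent functionals $u_1,u_2,u_3$. On each component of $Z$, either every edge is a multiple of $c$, or every edge is a positive multiple of some $u_i$.
\end{prop}

\begin{proof}
The cycles $w_U$ of distinct facets have disjoint supports. By Lemma \ref{L:tree}, there are exactly three facets, and their cycles span the balanced cycles. So the support of $\sum\theta_v\gamma_v$ consists of multiples of the $u_i$.

An edge joining poles $v_1$ and $v_2$ has coefficient $\theta_{v_1}+\theta_{v_2}$ in this cycle. Hence if $\theta_{v_1}>0$, the edge is a multiple of some $u_i$. It is then not a multiple of $c$, so $\theta_{v_2}>0$ too. The result follows because the part of $G$ in each component is connected.
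\end{proof}

\subsection{Diagrams with three labels}

From now on we discard the components on which every edge is a multiple of $c$. Flips do not change which components these are. Each remaining edge can be written $e=\lambda_eu_i$ with $\lambda_e>0$. We call $i$ its \emph{label} and $\lambda_e$ its \emph{weight}. Since $c$ is a combination of $u_1,u_2,u_3$ with positive coefficients, \emph{all three labels occur at every pole}.

A \emph{run} is a maximal sequence of consecutive half-edges with the same label. Its weight $\Lambda(R)$ is the sum of the weights of its members. A half-edge is \emph{first} or \emph{last} if it is so in its run. We write $j\to i$, and call $i$ a \emph{successor} of $j$ and $j$ a \emph{predecessor} of $i$, if some $j$-run is immediately followed by an $i$-run.

\begin{lem}\label{L:rigid}
For $i\neq j$ there are constants $a,b$ such that every $j$-edge $e$ satisfies:
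\begin{itemize}
\item[(F)] the $i$-runs immediately following the two half-edges of $e$ have total weight $a\lambda_e$;
\item[(P)] the $i$-runs immediately preceding them have total weight $b\lambda_e$.
\end{itemize}
Moreover, labels and weights can be kept unchanged under a flip.
\end{lem}

\begin{proof}
Flip the label $i$, and apply Proposition \ref{P:three} to the new diagram. One of its three facet functionals is $-u_i$. The former $j$-edges lie in the span of $u_i$ and $u_j$, and are not multiples of $u_i$. The same holds for the third label. So each of these two labels accounts for exactly one new facet, and the new $j$-edges are proportional to one another. By Lemma \ref{L:flip}(3), this gives (F) and the last statement. The mirror image flip gives (P).
\end{proof}

We will use the following consequences repeatedly.
\begin{itemize}
\item If $j\to i$, then every $j$-edge has a half-edge followed by $i$, and every $i$-edge has a half-edge preceded by $j$.
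\item In particular, every edge has a last half-edge and a first half-edge.
\item If a label has two successors, then each of its edges has one half-edge followed by each successor, so its runs have length one. The same holds for predecessors.
\end{itemize}

\begin{lem}\label{L:firstlast}
The involution $\iota$ maps the last half-edges onto the first half-edges.
\end{lem}

\begin{proof}
Suppose this fails for the label $i$. There are as many first as last half-edges with this label. So there is a last $x$ with $\iota x$ not first, and a first $x'$ with $\iota x'$ not last. Some $i$-run has length at least two, so $i$ has a unique successor $s$ and a unique predecessor.

\head{Case 1: $s$ has two predecessors.} Then $s$-runs have length one, and each $s$-edge is preceded by exactly one $i$-run. By (P), the weight of an $i$-run is a constant multiple of the weight of the $s$-run after it. By (F), there is a constant $\kappa$ such that every $i$-edge $e$ satisfies
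$$\sum_{R\text{ ending in a half-edge of }e}\Lambda(R)=\kappa\lambda_e.$$
Summing over all $i$-edges gives $\kappa=2$.

The edge $e'=\{x',\iota x'\}$ has a last half-edge, which must be $x'$. So $x'$ is a run by itself, and it is the only run ending in a half-edge of $e'$. The equation for $e'$ reads $\lambda_{e'}=2\lambda_{e'}$, a contradiction.

\head{Case 2: $i$ is the only predecessor of $s$.} If $s\to i$, then a pole containing $i$ contains only the labels $i$ and $s$, which is impossible. So the third label $q$ is both the only successor of $s$ and the only predecessor of $i$.

Flip $s$. The $s$-run after each last $i$-half-edge $z$ moves to the position before $\iota z$. The $i$-half-edges now followed by $q$ are exactly those that were last. The one that preceded $\iota x$ is now followed by $s$. So $i$ now has two successors.

Hence, if there are $n$ edges with label $i$, exactly $n$ of their half-edges were last, and the other $n$ are now followed by $s$. There are only $n$ runs with label $s$, so all of them have landed inside former $i$-runs. That is, $\iota z$ was not first for any last $z$. But if $z$ ends a run of length at least two, then $z$ is not first, so $\iota z$ must be. This is a contradiction.
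\end{proof}

Thus every half-edge is first or last, so runs have length one or two. The partner of a run of length one also has length one. For a run $R$ ending in $x$, let $R^*$ be the run beginning with $\iota x$. The map $R\mapsto R^*$ permutes the runs of each label.

\begin{prop}\label{P:cyclic}
After renumbering the labels, the runs around every pole have labels $1,2,3,1,2,3,\ldots$.
\end{prop}

\begin{proof}
Let $N_{ij}$ be the number of $i$-runs followed by a $j$-run. Counting the runs of each label in two ways gives
$$N_{12}-N_{21}=N_{23}-N_{32}=N_{31}-N_{13}.$$
Call this number $\delta$, and renumber so that $\delta\geq0$. The proposition follows from the next two sublemmas.

\begin{sublem}\label{SL:pos}
If $\delta>0$, then $N_{21}=N_{32}=N_{13}=0$.
\end{sublem}

\begin{proof}
Suppose otherwise. After a cyclic renumbering, $N_{21}>0$. Then $2$ has two successors and $1$ has two predecessors, so $N_{23}=N_{21}=N_{31}$. Hence $N_{32}=N_{13}=N_{31}-\delta$. If this were positive, then $3$ would have two successors, forcing $N_{32}=N_{31}$. So it is zero.

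The sequence of runs at each pole is therefore a concatenation of blocks $(12)^k3$. Since $N_{21}=N_{23}$, the average value of $k$ is two. Flipping $1$ replaces the block $(12)^k3$ by $2^{k-1}1213$. In the new diagram $2$ has two predecessors, so its runs have length one. Hence $k\leq2$ for every block, and so $k=2$ for every block.

Name the half-edges of a block $1,2,1',2'$ in order, omitting the $3$-run. Each $1$-edge has one half-edge with each predecessor, so $\iota$ exchanges the types $1$ and $1'$. Likewise it exchanges $2$ and $2'$.

Consider the ribbon subgraph of $G$ formed by the labels $1$ and $2$. Around a vertex the types repeat with period four. Along a boundary cycle they read $1,2',1',2,\ldots$, again with period four. The involution $J$ preserves types and exchanges left and right poles, so it acts freely on this subgraph. The quotient ribbon graph embeds in $\overline Z/J$, which is a union of spheres.

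A component of the quotient with $E$ edges has at most $E/2$ vertices and at most $E/2$ boundary cycles. This contradicts Euler's formula.
\end{proof}

\begin{sublem}
We have $\delta\neq0$.
\end{sublem}

\begin{proof}
Suppose that $\delta=0$, so that successors and predecessors coincide. Some label $j$ then has two predecessors. After flipping $j$, it has two successors. By Sublemma \ref{SL:pos} the new diagram also has $\delta=0$, so $j$ again has two predecessors. This persists however many times we flip $j$.

Let $G'$ be the ribbon graph formed by the other two labels. These flips do not change $G'$. Let $\tau$ send each half-edge of $G'$ to the next one at the same pole. Let $\mu_t(x)$ be the weight of the $j$-run that follows $x$ after $t$ flips, or zero if there is none. Then
$$\mu_{t+1}(\tau^{-1}\iota x)=\mu_t(x).$$

For $i\neq j$, condition (F) gives $\mu_t(x)+\mu_t(\iota x)=a_t\lambda_e$ on each $i$-edge $e=\{x,\iota x\}$. Each $j$-edge has exactly one half-edge preceded by $i$. Summing over $e$, we see that $a_t$ is the total weight of the $j$-edges divided by that of the $i$-edges. So $a_t$ does not depend on $t$.

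Let $\nu(x)$ be the average of the periodic sequence $(-1)^t\mu_t(x)$. We have shown that
$$\nu(\iota x)=-\nu(x)=\nu(\tau^{-1}\iota x).$$
Let $\varepsilon$ be $1$ at right poles and $-1$ at left poles. It follows that $\nu$ is a constant multiple of $\varepsilon$ on each component of $G'$.

Sum the cycles $\varepsilon(v)\gamma_v$ over the poles of one such component. The edges of $G'$ cancel, leaving the functional $\pm\big(\sum_x\varepsilon(x)\mu_t(x)\big)u_j$. This is also a multiple of $c$, so it is zero. Hence $\sum_x\varepsilon(x)\nu(x)=0$ on each component, and so $\nu=0$. In other words, the alternating sum of $\mu_0$ along each orbit of $\iota\tau$ vanishes.

Let $U$ be the set of $j$-edges, and let $S\subset X$ be a regular neighborhood of their union. Make these edges horizontal, as in the proof of Lemma \ref{L:flip}. A boundary curve of $S$ runs to the right along $R(x)$, then to the left along $R(\iota\tau x)$, and so on. Its functional is one of these alternating sums times $u_j$, so it is zero.

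Finally, let $\rho\in T$ be dual to the cycle $w_U$ of Lemma \ref{L:facet}. Then $u_j(\rho)=\langle\rho,\rho\rangle=0$, so $w_U$ has zero intersection with every cycle in $S$. It is therefore homologous to a combination of boundary curves of $S$, and its functional is zero. But its functional is $u_j$.
\end{proof}

This completes the proof of Proposition \ref{P:cyclic}.
\end{proof}

\subsection{Proof of Theorem \ref{T:stretch}}

Rescale the $u_i$ so that the three labels have equal total weight. Summing (F) over the edges of one label shows that its constant is $a=2$ when $i$ is the successor of $j$.

Suppose that a run $R$ ends in a half-edge of $e$. Put $m(R)=\lambda_e/2$ if $R$ has length one, and $m(R)=\lambda_e$ if it has length two. In both cases
$$\Lambda(R^*)=m(R)+m(R^*).$$
Write $R^+$ for the run after $R$. According to whether $R$ has length two or one, (F) becomes
$$m(R)=\tfrac12\Lambda(R^+)\qquad\text{or}\qquad m(R)=\tfrac14\big(\Lambda(R^+)+\Lambda((R^*)^+)\big).$$

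So $m(R)$ is an average of values of $m$. These include its values at $R^+$ and at the preimage of $R^+$ under $*$. The permutations $+$ and $*$ together act transitively on the runs in a component of $Z$. By the maximum principle, $m$ is constant on each component.

We now build $Y$. For each $i$, take a horizontal strip with a marked point on each boundary line, the two points differing by $u_i(\omega)$. Fold each bottom line at its marked point, creating a simple pole. Glue the right half of the $i$th top line to the left half of the $(i+1)$st, with indices modulo three. This creates one zero, of angle $3\pi$, so $Y\in\cQ(1,-1^3,-2)$.

We map a component of $Z$ to $mY$ one strip at a time. If the half-edges of an $i$-strip are runs of length one, its edge has period $2mu_i(\omega)$. We fold it two-to-one onto the $i$th strip of $mY$, by rotating about the midpoint of the edge. Any other $i$-strip has period $mu_i(\omega)$, and exactly one of its boundary lines is glued to other $i$-strips. We map it isometrically, sending that line to the folded line.

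By Proposition \ref{P:cyclic} these maps respect the gluings. They define a tidy cover. \qed

\section{Dimension at least five}\label{S:hodge}

By Theorem \ref{T:full}, the following completes the proof of Theorem \ref{T:prim}.

\begin{thm}\label{T:hodge}
Let $\cM$ be the orbit closure of a primitive hyperelliptic surface of genus $g$, and let $r$ be its rank. If $r\geq3$, or if $r=2$ and $\rel(\cM)>0$, then $r=g$.
\end{thm}

We work near a very general point $(X,\omega)\in\cM$. It is primitive, and the holomorphic maps below have constant rank near it.

Moreover, every automorphism of $X$ that scales $\omega$ does so by $\pm1$. Otherwise $\omega$ would lie in an eigenspace, with non-real eigenvalue, of one of countably many integral maps. None of these eigenspaces contains $p(T)$. By primitivity, the only such automorphisms are thus the identity and $J$.

We will use primitivity in the following form. Let $f$ be a nonconstant meromorphic function on $X$, and put $\partial h=dh/\omega$. Then \emph{the functions $\partial^nf$ generate $\bC(X)$}. Indeed, $\omega=df/\partial f$ descends to the curve with the function field that they generate.

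\subsection{Counting deformations}

Write $H=H^{1,0}(X)=V\oplus W$, where $V$ is as in Theorem \ref{T:filip} and $W$ is the part of $H$ orthogonal to $p(T_\bC)$. We must show that $W=0$.

We identify $H$ with the binary forms of degree $g-1$. For subspaces $A,B\subset H$, let $A\cdot B$ be the span of their products. The space $H\cdot H$ is the cotangent space at $X$ to the moduli space of hyperelliptic curves. Let $\Xi\subset(H\cdot H)^*$ be the image of the tangent space of $\cM$.

For $\xi\in\Xi$ and holomorphic forms $\alpha,\gamma$, the number $\xi(\alpha\gamma)$ is a fixed nonzero multiple of $\langle\nabla_\xi\alpha,\gamma\rangle$. Here $\nabla$ is the Gauss--Manin connection. Since $p(T_\bC)$ is flat, $\Xi$ annihilates $V\cdot W$. We say that $\xi$ \emph{kills} $\alpha$ if it annihilates $\alpha H$.

\begin{lem}\label{L:fiber}
The set $F$ of nearby forms in $\cM$ on the same curve $X$ has dimension at most $\rel(\cM)+1$. Hence $\dim\Xi\geq2r-1$.
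\end{lem}

\begin{proof}
The set $F$ is a submanifold of $V$. Work at a general point of $F$, so that zeros lying in the base locus of $V$ do not move. Fix $\alpha\in V$ vanishing at none of the other zeros.

By Theorem \ref{T:filip}, the relative class of $\alpha$ lies in $T_\bC$ at every point of $F$. Its derivative along a tangent vector $\dot\omega$ to $F$ therefore lies in $T_\bC\cap\ker p$. This derivative is represented by the function $z\mapsto\alpha(\dot z)$ on $\Sigma$.

That function is odd under $J$, so its class vanishes only if every $\dot z$ is zero. In that case $\dot\omega$ is a multiple of $\omega$. This proves the first claim. The second follows because $\dim\cM=2r+\rel(\cM)$.
\end{proof}

Write an arc in $\cM$ as a family of curves $y^2=P_t(x)$, unbranched at infinity. Let $\partial_t$ denote differentiation at fixed $x$, at $t=0$.

\begin{lem}\label{L:D}
Suppose that the tangent vector to the arc kills a nonzero subspace $V_0\subset V$. Then the forms $\alpha\in V_0$ extend to holomorphic families $\alpha_t\in V_t$, and there is a rational vector field $\chi$ on $\bP^1$, such that $D=\partial_t-\chi$ satisfies $D\alpha=0$ for all $\alpha\in V_0$.

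For any family $\beta_t$ of holomorphic forms, $D\beta$ has no residues and represents $\nabla\beta$. For any nonzero $\alpha\in V_0$, it is locally the sum of a holomorphic form and $d(h\beta/\alpha)$, with $h$ holomorphic.
\end{lem}

Here $D$ acts on forms by the Lie derivative.

\begin{proof}
For any extension of $\alpha\in V_0$ we have $\nabla\alpha\in V$, so we can adjust the extension to make $\nabla\alpha=0$. Then $\partial_t\alpha=dG_\alpha$ for a meromorphic function $G_\alpha$ that is odd under $J$.

Near each point there is a local vector field $\chi_0$ such that $\partial_t-\chi_0$ is holomorphic on the total space of the family. It is zero away from the Weierstrass points, and at such a point it compensates for the motion of the branch point. So $G_\alpha-\alpha(\chi_0)$ is holomorphic.

It follows that $G_\alpha\alpha'-G_{\alpha'}\alpha$ is a holomorphic form, for all $\alpha,\alpha'\in V_0$. It is $J$-invariant, so it is zero. Thus $\chi=G_\alpha/\alpha$ does not depend on $\alpha$, and $D\alpha=0$.

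Finally, $D\beta=\partial_t\beta-d(\beta(\chi))$, and we take $h=\alpha(\chi_0)-G_\alpha$.
\end{proof}

\begin{lem}\label{L:count}
Let $Q=(V\cdot H)/(V\cdot W)$. Then $\Xi$ maps isomorphically to $Q^*$, and
$$\dim Q=2r-1,\qquad\dim F=\rel(\cM)+1.$$
If a plane $S\subset V$ has the same base divisor as $V$, then multiplication gives an isomorphism $(S\otimes V)/\Lambda^2S\to Q$.
\end{lem}

\begin{proof}
We first show that $\Xi\to Q^*$ is injective. If not, the constant rank theorem gives an arc through $(X,\omega)$ along which $V$ is flat but the curve $X_t$ varies. Apply Lemma \ref{L:D} at every $t$, with $V_0=V$ and the flat extensions.

Let $\omega_t$ be the flat extension of $\omega$, and let $f_t$ be a ratio of two independent flat sections of $V$. The functions $(d/\omega_t)^nf_t$ are annihilated by $D$, which is holomorphic near a general point of $X$. They are constant along its flow, so they satisfy the same algebraic relations for all small $t$.

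At $t=0$ these functions generate $\bC(X)$. So they define nonconstant maps $X_t\to X$, which are isomorphisms by Riemann--Hurwitz. This is a contradiction.

Next, divide the binary forms in $V$ by their greatest common divisor, leaving forms of some degree $e\leq g-1$. A basis of $S$ becomes a coprime pair, so $S\cdot H$ has dimension $2g-(g-e)=g+e$. This is the dimension of the space of all forms of degree $g-1+e$. Hence $S\cdot H=V\cdot H$, and $S\cdot V$ surjects onto $Q$. We obtain
$$2r-1\leq\dim\Xi\leq\dim Q\leq\dim\,(S\otimes V)/\Lambda^2S=2r-1,$$
and all the claims follow.
\end{proof}

\subsection{The case of equality}

\begin{lem}\label{L:rnc}
There are a form $\beta\in V$ and a meromorphic function $f$ such that $\beta,f\beta,\ldots,f^{r-1}\beta$ is a basis of $V$.
\end{lem}

\begin{proof}
This is trivial if $r=2$, so assume $r\geq3$. The determinant of $(S\otimes V)/\Lambda^2S\to Q$ is a section of $\mathcal O(r-1)$ on the Grassmannian of planes $S\subset V$. By Lemma \ref{L:count}, it can vanish only where $S$ has an extra base point.

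That locus is the Chow hypersurface of the image of $X$ in $\bP(V^*)$. It is irreducible, and its degree is the degree of the image curve. The determinant must vanish somewhere, so this degree is at most $r-1$. A nondegenerate curve of degree at most $r-1$ in $\bP^{r-1}$ is a rational normal curve.
\end{proof}

\begin{lem}\label{L:log}
Write $\beta=A\,df$ and $A'=dA/df$. Then $A'/A$ is a rational function of $f$.
\end{lem}

\begin{proof}
It suffices to show that $A'/A$ is constant on $f^{-1}(s)$ for an open set of $s$. We only consider regular values $s$ over which $\beta$ does not vanish.

\head{Case 1: $r=2$ and $\rel(\cM)>0$.} Since $F\subset V$ has dimension $\rel(\cM)+1$, it is open in $V$ and $\rel(\cM)=1$. So $(f-s)\beta\in\cM$ for an open set of $s$. The moving zeros of this form are the points $z(s)\in f^{-1}(s)$, and $\beta(\dot z)=A(z(s))$.

As in the proof of Lemma \ref{L:fiber}, these numbers form an odd function on $\Sigma$ whose class lies in the fixed line $T_\bC\cap\ker p$. So their ratios do not depend on $s$, which gives the claim.

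\head{Case 2: $r\geq3$.} The space $V\cdot V$ consists of the forms $P(f)\beta^2$ with $\deg P\leq2r-2$. By Lemma \ref{L:count} it maps isomorphically to $Q$. So some $\xi\in\Xi$ sends each $P(f)\beta^2$ to $P(s)$. This $\xi$ kills
$$\alpha_1=(f-s)\beta\qquad\text{and}\qquad\alpha_2=(f-s)^2\beta,$$
and it does not kill $\beta$.

Take an arc tangent to $\xi$, and let $D$ be given by Lemma \ref{L:D} for the span of $\alpha_1$ and $\alpha_2$. Lemma \ref{L:rnc} holds along the arc, with $f_t$ and $\beta_t$ holomorphic in $t$. The extensions of the $\alpha_k$ thus have the form $P_{k,t}(f_t)\beta_t$ for polynomials $P_{k,t}$. The equation $D(\alpha_2/\alpha_1)=0$ gives $Df\in\bC(f)$. Then $D\alpha_1=0$ gives
$$D\beta=B(f)\beta$$
for a rational function $B$.

Since $\xi$ does not kill $\beta$, the form $D\beta$ is not holomorphic. Since $\beta/\alpha_1=1/(f-s)$, its poles lie over $s$ and have order at most two. It has no residues. So $B$ has a double pole at $s$, and up to a nonzero factor
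$$B(f)=(f-s)^{-2}+\kappa(f-s)^{-1}+\cdots.$$
The residue of $B(f)A\,df$ at $z\in f^{-1}(s)$ is $A'(z)+\kappa A(z)$. Hence $A'/A=-\kappa$ on the whole fiber.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:hodge}]
Let $\psi$ be a germ of a biholomorphism of $X$ with $f\circ\psi=f$. By Lemma \ref{L:log}, $\psi^*\beta=\zeta\beta$ for a constant $\zeta$. Since $\omega/\beta$ is a polynomial in $f$, also $\psi^*\omega=\zeta\omega$. Therefore $\psi^*(\partial^nf)=\zeta^{-n}\partial^nf$ for all $n$.

These functions generate $\bC(X)$, so $\psi$ extends to an automorphism of $X$ that scales $\omega$. It must be the identity or $J$. Hence $f$ has degree two, and it is the hyperelliptic map.

In the notation of the proof of Lemma \ref{L:count}, this means that $e=r-1$, so $\dim V\cdot H=g+r-1$. Suppose that $W\neq0$. Comparing orders of vanishing at a point of $\bP^1$ gives
$$\dim V\cdot W\geq\dim V+\dim W-1=g-1.$$
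Then $\dim Q\leq r<2r-1$, which contradicts Lemma \ref{L:count}.
\end{proof}

\subsection{Open problems}

The rank two argument relies on the quotient surface being a sphere, most importantly in Lemma \ref{L:tree}.

\begin{prob}
Describe the cones $K$ for rank two subvarieties of genus one strata. Does this lead to a classification that includes the gothic locus?
\end{prob}

\begin{prob}
Extend Section \ref{S:hodge} to quadratic differentials of genus $h$, when the rank is large compared with $h$ and the number of poles is arbitrary.
\end{prob}

\begin{thebibliography}{EMMW20}

\bibitem[AEM17]{AEM} A. Avila, A. Eskin, and M. M\"oller, \emph{Symplectic and isometric $\mathrm{SL}(2,\bR)$-invariant subbundles of the Hodge bundle}, J. Reine Angew. Math. \textbf{732} (2017).

\bibitem[AEZ16]{AEZ} J. Athreya, A. Eskin, and A. Zorich, \emph{Right-angled billiards and volumes of moduli spaces of quadratic differentials on $\bC P^1$}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{49} (2016).

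\bibitem[AN20]{AN} D. Aulicino and D.-M. Nguyen, \emph{Rank 2 affine manifolds in genus 3}, J. Differential Geom. \textbf{116} (2020).

\bibitem[Api18]{Ap18} P. Apisa, \emph{$\mathrm{GL}_2\bR$ orbit closures in hyperelliptic components of strata}, Duke Math. J. \textbf{167} (2018); arXiv:1508.05438.

\bibitem[Api20]{Ap20} P. Apisa, \emph{$\mathrm{GL}_2\bR$-invariant measures in marked strata: generic marked points, Earle--Kra for strata and illumination}, Geom. Topol. \textbf{24} (2020).

\bibitem[Api21]{Ap21} P. Apisa, \emph{Billiards in right triangles and orbit closures in genus zero strata}, arXiv:2110.07540.

\bibitem[AW20]{AWd} P. Apisa and A. Wright, \emph{Reconstructing orbit closures from their boundaries}, arXiv:2011.08807.

\bibitem[AW21]{AWm} P. Apisa and A. Wright, \emph{Marked points on translation surfaces}, Geom. Topol. \textbf{25} (2021).

\bibitem[AW23]{AWh} P. Apisa and A. Wright, \emph{High rank invariant subvarieties}, Ann. of Math. \textbf{198} (2023).

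\bibitem[BMQS22]{BMQS} A. Barbieri, M. M\"oller, Y. Qiu, and J. So, \emph{Quadratic differentials as stability conditions: collapsing subsurfaces}, arXiv:2212.08433.

\bibitem[CW21]{CW} D. Chen and A. Wright, \emph{The WYSIWYG compactification}, J. Lond. Math. Soc. \textbf{103} (2021).

\bibitem[EFW18]{EFW} A. Eskin, S. Filip, and A. Wright, \emph{The algebraic hull of the Kontsevich--Zorich cocycle}, Ann. of Math. \textbf{188} (2018).

\bibitem[EM18]{EM} A. Eskin and M. Mirzakhani, \emph{Invariant and stationary measures for the $\mathrm{SL}(2,\bR)$ action on moduli space}, Publ. Math. IH\'ES \textbf{127} (2018).

\bibitem[EMM15]{EMM} A. Eskin, M. Mirzakhani, and A. Mohammadi, \emph{Isolation, equidistribution, and orbit closures for the $\mathrm{SL}(2,\bR)$ action on moduli space}, Ann. of Math. \textbf{182} (2015).

\bibitem[EMMW20]{EMMW} A. Eskin, C. McMullen, R. Mukamel, and A. Wright, \emph{Billiards, quadrilaterals and moduli spaces}, J. Amer. Math. Soc. \textbf{33} (2020).

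\bibitem[Fil16a]{FiA} S. Filip, \emph{Semisimplicity and rigidity of the Kontsevich--Zorich cocycle}, Invent. Math. \textbf{205} (2016).

\bibitem[Fil16b]{FiB} S. Filip, \emph{Splitting mixed Hodge structures over affine invariant manifolds}, Ann. of Math. \textbf{183} (2016).

\bibitem[HKK17]{HKK} F. Haiden, L. Katzarkov, and M. Kontsevich, \emph{Flat surfaces and stability structures}, Publ. Math. IH\'ES \textbf{126} (2017).

\bibitem[Kau98]{Ka} M. Kauer, \emph{Derived equivalence of graph algebras}, Contemp. Math. \textbf{229} (1998).

\bibitem[Lin15]{Li} K. Lindsey, \emph{Counting invariant components of hyperelliptic translation surfaces}, Israel J. Math. \textbf{210} (2015).

\bibitem[McM07]{Mc} C. McMullen, \emph{Dynamics of $\mathrm{SL}_2(\bR)$ over moduli space in genus two}, Ann. of Math. \textbf{165} (2007).

\bibitem[MMW17]{MMW} C. McMullen, R. Mukamel, and A. Wright, \emph{Cubic curves and totally geodesic subvarieties of moduli space}, Ann. of Math. \textbf{185} (2017).

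\bibitem[M\"ol06]{Mo} M. M\"oller, \emph{Periodic points on Veech surfaces and the Mordell--Weil group over a Teichm\"uller curve}, Invent. Math. \textbf{165} (2006).

\bibitem[MW17]{MW17} M. Mirzakhani and A. Wright, \emph{The boundary of an affine invariant submanifold}, Invent. Math. \textbf{209} (2017).

\bibitem[MW18]{MW18} M. Mirzakhani and A. Wright, \emph{Full-rank affine invariant submanifolds}, Duke Math. J. \textbf{167} (2018).

\bibitem[NP18]{NP} J. C. Naranjo and G. P. Pirola, \emph{Hyperelliptic Jacobians and isogenies}, Adv. Math. \textbf{335} (2018); arXiv:1705.10154.

\bibitem[NW14]{NW} D.-M. Nguyen and A. Wright, \emph{Non-Veech surfaces in $\cH^{\mathrm{hyp}}(4)$ are generic}, Geom. Funct. Anal. \textbf{24} (2014).

\bibitem[Pir89]{Pi} G. P. Pirola, \emph{Curves on generic Kummer varieties}, Duke Math. J. \textbf{59} (1989).

\bibitem[Sot24]{So} V. Soto, \emph{Generalized Kauer moves and derived equivalences of Brauer graph algebras}, J. Algebra (2024).

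\bibitem[SW04]{SW} J. Smillie and B. Weiss, \emph{Minimal sets for flows on moduli space}, Israel J. Math. \textbf{142} (2004).

\bibitem[SY26]{SY} P. Saldin and R. Yang, \emph{Rank 2 affine invariant subvarieties in $\cH(6)$}, arXiv:2608.02855.

\bibitem[Wri14]{Wfield} A. Wright, \emph{The field of definition of affine invariant submanifolds of the moduli space of abelian differentials}, Geom. Topol. \textbf{18} (2014).

\bibitem[Wri15]{Wcyl} A. Wright, \emph{Cylinder deformations in orbit closures of translation surfaces}, Geom. Topol. \textbf{19} (2015).

\bibitem[Yan26]{Ya} R. Yang, \emph{Rank and rel in strata of Abelian differentials}, arXiv:2611.25118.

\end{thebibliography}
\end{document}
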